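\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\I{{\mathbf 1}}
\def\eps{\varepsilon}

\begin{document}

\title{On the first hitting times of arbitrary barriers by one-dimensional elliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the first time at which a one-dimensional uniformly elliptic diffusion reaches a moving barrier on which no smoothness is imposed. For every continuous barrier, we identify the Lebesgue decomposition of the law of this time. The law is equivalent to Lebesgue measure on an explicit set, which depends on the barrier alone, and it is singular outside that set. This gives a necessary and sufficient condition for the existence of a first passage density. We then turn to the joint law of the hitting time and the hitting position. For a continuous barrier it is carried by a set of parabolic Hausdorff dimension at most $2$. In contrast, we construct a compact space-time barrier for which it charges no set of dimension less than $2+\delta$, with $\delta>0$. Hence the theorem of Jones and Wolff on harmonic measure has no analogue for the heat equation, even in one space dimension.
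\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the solution of the one-dimensional stochastic differential equation
\begin{equation}\label{sde}
X_t=x_0+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\,dW_s,\qquad t\ge0,
\end{equation}
driven by a Brownian motion $W$, with $\sigma$ uniformly elliptic. Given a continuous function $L:[0,T]\to\R$ such that $L(0)<x_0$, we are concerned with the first hitting time
$$
\tau_L=\inf\{t\ge0:\ X_t\le L(t)\}.
$$
The first question to ask about $\tau_L$ is whether it has a density. In several applications one cannot assume that $L$ is smooth. In mean-field models of neurons or of defaults, for example, the effective barrier is one of the unknowns and is a priori only monotone \cite{DIRT15}, and it contains a Brownian path when there is a common noise \cite{LS21}.

For a constant barrier the question is well understood. Frikha, Kohatsu-Higa and Li \cite{FKL16}, whose work is our starting point, use the parametrix method to obtain the density of the hitting time and that of the killed process, together with Gaussian bounds, for a bounded measurable drift and a H\"older continuous diffusion coefficient. For Brownian motion and a continuously differentiable barrier, the existence of a continuous density goes back to Strassen \cite{Str67}, see also Ferebee \cite{Fer82} and Peskir \cite{Pes02}.

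Rougher barriers have been studied mostly in harmonic analysis, where the law of $(\tau_L,X_{\tau_L})$ for Brownian motion is called, after a time reversal, caloric measure. Kaufman and Wu \cite{KW80} found a $\frac12$-H\"older barrier for which the law of $\tau_L$ is singular. Lewis and Silver \cite{LS88} determined the moduli of continuity that guarantee a density. Lewis and Murray \cite{LM95} proved that the law is given by an $A_\infty$ weight when $L$ has a half derivative in BMO. The converse of this quantitative statement, for parabolic Lipschitz graphs in any dimension, is due to Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN25}. These results concern barriers that are $\frac12$-H\"older from the outset, and conditions that hold uniformly in position and scale. They do not say whether a given barrier produces a density, nor where this density is positive.

Our first result answers both questions for every continuous barrier. Let
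\begin{equation}\label{envelope}
L_M(s)=\max_{0\le s'\le T}\big\{L(s')-M|s-s'|^{1/2}\big\},\qquad 0\le s\le T,
\end{equation}
be the smallest function above $L$ which is $\frac12$-H\"older with constant $M$, and put
\begin{equation}\label{def:R}
\mathcal R(L)=\Big\{t\in(0,T):\ \int_0^T\frac{|L_M(s)-L(t)|^2}{|s-t|^2}\,ds<\infty\ \text{ for some } M\in\N\Big\}.
\end{equation}
We prove in Theorem \ref{main:density} that \emph{the law of $\tau_L$ is equivalent to Lebesgue measure on $\mathcal R(L)$ and singular on $(0,T)\setminus\mathcal R(L)$}. This is the counterpart, for the first passage problem, of the theorems of McMillan \cite{McM69} and of Bishop and Jones \cite{BJ94} on the harmonic measure of a Jordan domain. Integrals of the type \eqref{def:R} come from the work of Stein and Zygmund \cite{SZ65} on fractional differentiability. We are not aware of such a description of the law of $\tau_L$ even for $\frac12$-H\"older barriers.

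Our second result concerns the most general barrier, namely a closed subset $K$ of space-time, with hitting time $\tau_K=\inf\{t\ge0:(t,X_t)\in K\}$. The natural question is now the size of the sets that carry the law of $(\tau_K,X_{\tau_K})$. Size is measured by the parabolic Hausdorff dimension of Taylor and Watson \cite{TW85}, for which a constant threshold has dimension $2$ and the plane has dimension $3$. Harmonic measure in the plane never has a larger dimension than it has on a straight line, by the theorems of Makarov \cite{Mak85} for simply connected domains and of Jones and Wolff \cite{JW88} in general. Wolff \cite{Wol95} showed that the corresponding statement fails in $\R^3$. For caloric measure in $n$ space dimensions, Badger and Genschaw \cite{BG25} proved, by extending a method of Bourgain \cite{Bou87}, that the dimension is at most $n+2-\beta_n$ for some $\beta_n>0$. The analogue of the Jones--Wolff theorem would be the bound $n+1$. Wolff's example excludes it for $n\ge3$, and to our knowledge the cases $n=1,2$ were undecided. We prove in Theorem \ref{main:dimension} that \emph{this bound is false already for $n=1$}, and therefore for every $n$, although it does hold when the barrier is the graph of a continuous function of time.

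Let us describe the methods. The equivalence on $\mathcal R(L)$ is deduced from the theorem of Lewis and Murray by a localization argument. The difficulty lies in the converse, since a continuous barrier offers no boundary Harnack principle and no doubling property. We use instead the fact, known from the inverse first passage problem \cite{CCCS06}, that the distribution function of the killed process solves an obstacle problem in which the obstacle is the distribution function $F$ of $\tau_L$. We perform a blow-up, in the manner of \cite{CPS04}, at any time where $F$ has a finite positive derivative. The degenerate limits are ruled out by two properties of Gaussian measures, log-concavity and positive association. An integration by parts then yields \eqref{def:R}. The idea of recovering half a derivative of the boundary from a square function estimate for the Green function is taken from \cite{BHMN25}.

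For the dimension we follow the strategy of Wolff, which is to find one perturbation of a flat boundary that increases the entropy of the hitting law and to repeat it at all scales. Our perturbation consists in switching the threshold off during a unit of time, after which the process can reach it from both sides. The resulting change of entropy is an explicit integral, whose sign can be determined by hand.

The paper is organized as follows. Section \ref{sec:prelim} contains the assumption on the coefficients, the reduction to Brownian motion and a comparison lemma. Section \ref{sec:density} deals with the existence of a density. Its main result is Theorem \ref{main:density}, and it ends with some applications. Section \ref{sec:dimension}, which can be read independently of Section \ref{sec:density}, deals with the dimension of the joint law and leads to Theorem \ref{main:dimension}. Two computations are postponed to an appendix.

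\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $g(t,y)=(2\pi t)^{-1/2}e^{-y^2/(2t)}$, $P_t$ for the convolution with $g(t,\cdot)$, and $\Phi$ for the standard normal distribution function. The letter $B$ denotes a Brownian motion, which starts from $y$ at time $s$ under $\P_{s,y}$. A function is \emph{caloric} if $\partial_tv=\frac12\partial_x^2v$, subcaloric if $\partial_tv\le\frac12\partial_x^2v$, and supercaloric if the reverse inequality holds. Since points are polar, the maximum principle for bounded functions allows finitely many exceptional boundary points. Distances, balls and the Hausdorff dimension $\dim$ in space-time refer to the metric $\max(|t-s|^{1/2},|x-y|)$. The constant $C$ may change at each occurrence.

A \emph{continuous barrier} is a continuous function on $[0,T]$, extended to $\R$ by its values at $0$ and $T$. A \emph{H\"older barrier} is one that is H\"older continuous with exponent $\frac12$. For such a barrier $\gamma$ we set
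$$
\mathcal I_\gamma(t)=\int_\R\frac{|\gamma(s)-\gamma(t)|^2}{|s-t|^2}\,ds.
$$
Thus $t\in(0,T)$ belongs to $\mathcal R(L)$ if and only if $L_M(t)=L(t)$ and $\mathcal I_{L_M}(t)<\infty$ for some $M\in\N$.

\subsection{Reduction to Brownian motion and comparison of hitting laws}\label{sec:reduction}
We work under the following condition.

\medskip
\noindent\textbf{Assumption (H).}
\begin{itemize}
\item[(i)] $\sigma$ is Lipschitz continuous and lies between two positive constants.
\item[(ii)] $b$ is bounded and measurable.
\end{itemize}
\medskip

The map $\Lambda(x)=\int_0^xdy/\sigma(y)$ is increasing and bi-Lipschitz, and $d\Lambda(X_t)=dW_t+(b/\sigma-\sigma'/2)(X_t)\,dt$. By Girsanov's theorem, the law of $\Lambda(X)$ on a bounded time interval is equivalent to that of a Brownian motion. As our theorems are statements about null sets, we take $X=B$ in all lemmas and propositions, and we return to \eqref{sde} in the theorems.

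For a continuous barrier $L$, let $\omega_L$ be the restriction to $(0,T)$ of the law of $\tau_L$. If $N\subset(0,T)$ is a Borel set, the function
$$
h_L(s,y)=\P_{s,y}(\tau_L\in N),\qquad y>L(s),
$$
where $\tau_L$ is the first hitting time after $s$, is a bounded smooth solution of $\partial_sh+\frac12\partial_y^2h=0$. If it vanishes at some point $(0,y)$, it vanishes for all $s\ge0$ by the strong maximum principle. Hence the null sets of $\omega_L$ do not depend on the starting point, and when two barriers are compared we may start above both.

The next lemma says that these null sets are of a local nature. Statements of the same kind for harmonic measure can be found in \cite{AAM19}.

\begin{lem}\label{locality}
Let $L$ be a continuous barrier, $\gamma$ a H\"older barrier and $E=\{L=\gamma\}$. Then $\omega_L|_E\ll\omega_\gamma|_E$. If moreover $L\le\gamma$, or if $L$ is also a H\"older barrier, the two restrictions are equivalent.
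\end{lem}

\begin{proof}
Let $N\subset E\cap(0,T)$ be a compact set with $\omega_\gamma(N)=0$, so that $h_\gamma=0$. Almost surely, for every rational $q$ with $B_q>\gamma(q)$, the first hitting time of $\gamma$ after $q$ is not in $N$. Therefore, almost surely on $\{\tau_L\in N\}$, there are times $s<\tau_L$ arbitrarily close to $\tau_L$ such that $L(s)<B_s\le\gamma(s)$.

Let $M$ be the H\"older constant of $\gamma$. We claim that
\begin{equation}\label{h:bound}
h_L(s,y)\le\Phi(M)<1\qquad\text{whenever } L(s)<y\le\gamma(s).
\end{equation}
Indeed $s\notin N$. We may assume that $N$ has a first point $s'$ after $s$. With probability at least $\Phi(-M)$ one has $B_{s'}<\gamma(s)-M\sqrt{s'-s}\le\gamma(s')=L(s')$. In that case $s<\tau_L<s'$, so that $\tau_L\notin N$.

For $s<\tau_L$, the process $h_L(s,B_s)$ coincides with the continuous martingale $\P(\tau_L\in N\,|\,\mathcal F_s)$ of the Brownian filtration. On $\{\tau_L\in N\}$ it thus tends to $1$ as $s\uparrow\tau_L$. In view of \eqref{h:bound}, $\omega_L(N)=0$. This proves the first assertion.

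If $L$ is a H\"older barrier, we exchange the roles of $L$ and $\gamma$. If $L\le\gamma$, we note that $\tau_L=\tau_\gamma$ on $\{\tau_\gamma\in E\}$.
\end{proof}

\section{Existence of a density for a continuous barrier}\label{sec:density}

In this section $L$ is a fixed continuous barrier. In Section \ref{sec:sufficient} we show that the condition in \eqref{def:R} is sufficient. Its necessity occupies Sections \ref{sec:blowup} and \ref{sec:energy}, and Section \ref{sec:appli} collects some consequences.

\subsection{A sufficient condition}\label{sec:sufficient}
We shall use the following known result.

\begin{theorem}[Lewis and Murray \cite{LM95}]\label{LM}
Let $\gamma$ be a H\"older barrier such that
\begin{equation}\label{carleson}
\int_I\int_I\frac{|\gamma(s)-\gamma(t)|^2}{|s-t|^2}\,ds\,dt\le C|I|\qquad\text{for every interval } I.
\end{equation}
Then $\omega_\gamma$ is equivalent to Lebesgue measure on $(0,T)$.
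\end{theorem}

In \cite{LM95} the hypothesis is that the half derivative of $\gamma$ belongs to BMO, which is equivalent to \eqref{carleson} by a theorem of Strichartz \cite{Str80}. The conclusion obtained there is the stronger $A_\infty$ property.

\begin{prop}\label{sufficient}
Let $\gamma\ge L$ be a H\"older barrier. Then $\omega_L$ is equivalent to Lebesgue measure on the set $\{t\in(0,T):\gamma(t)=L(t),\ \mathcal I_\gamma(t)<\infty\}$.
\end{prop}

\begin{proof}
The set $E_n=\{t\in[0,T]:\mathcal I_\gamma(t)\le n\}$ is compact by Fatou's lemma. By Lemma \ref{extension}, there is a H\"older barrier $\tilde\gamma$ which satisfies \eqref{carleson} and equals $\gamma$ on $E_n$. By Lemma \ref{locality}, $\omega_L$ is equivalent to $\omega_\gamma$ on $\{L=\gamma\}$, and $\omega_\gamma$ is equivalent to $\omega_{\tilde\gamma}$ on $E_n$. We conclude with Theorem \ref{LM}, since $n$ is arbitrary.
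\end{proof}

\subsection{The killed process near a point of differentiability}\label{sec:blowup}
For $t>0$ and $x\in\R$, let
$$
F(t)=\P(\tau_L\le t),\qquad w(t,x)=\P(\tau_L>t,\ B_t\le x),\qquad \Omega=\{(t,x):t>0,\ x>L(t)\}.
$$
Then $\Omega=\{w>0\}$, and $u=\partial_xw$ is the density of the killed process. We call a pair of continuous functions $(w,F)$ on $(a,\infty)\times\R$, where $a\ge-\infty$ and $F$ depends on time only, \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(P1)] $0\le w\le C(1+|t|+x^2)$, and $w(t,\cdot)$ is non-decreasing and log-concave.
\item[(P2)] $0\le P_{t-s}w(s,\cdot)-w(t,\cdot)\le F(t)-F(s)$ for $s<t$.
\item[(P3)] $w+F$ is caloric on $\{w>0\}$.
\end{itemize}

The pair defined above is admissible with $a=0$. It is continuous because $\P(\tau_L=t)\le\P(B_t=L(t))=0$. The conditions $B_t\le x$ and $B>L$ on $[0,t]$ define a convex set of couples $(x,B)$, so that log-concavity follows from Pr\'ekopa's theorem \cite{Pre73} by time discretization. Property (P2) holds because $P_{t-s}w(s,\cdot)(x)=\P(\tau_L>s,B_t\le x)$. Finally, the strong Markov property gives
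$$
w(t,x)+F(t)=\P(B_t\le x)+\E\Big[\I_{\{\tau_L<t\}}\Phi\Big(\frac{L(\tau_L)-x}{\sqrt{t-\tau_L}}\Big)\Big].
$$
The function under the expectation is bounded, and it is caloric outside the half-line $\{\tau_L\}\times(-\infty,L(\tau_L)]$, which does not meet $\Omega$. This proves (P3).

We begin with the growth and non-degeneracy estimates which are customary for obstacle problems. Here they require information on $F$ at a single time.

\begin{lem}\label{growth}
Let $(w,F)$ be admissible, let $x_1\in\R$, and let $0<2R_0^2<t_1-a$.
\begin{itemize}
\item[(i)] Assume that $w(t_1,x_1)=0$ and that $F(t_1)-F(t_1-h)\le Ah$ for $0\le h\le2R_0^2$. Let $\mathrm{M}(\rho)$ be the supremum of $w$ on the ball of center $(t_1,x_1)$ and radius $\rho$, and let $\Theta(R)=\sup_{\rho\ge R}\rho^{-2}\mathrm M(\rho)$. Then $\Theta(R)\le\max(\Theta(R_0),CA)$ for all $R>0$, with an absolute constant $C$.
\item[(ii)] Assume that $w(t_1,x)>0$ for all $x>x_1$ and that $F(t_1)-F(t_1-h)\ge2\mu h$ for $0\le h\le R_0^2$, with $\mu>0$. Then, for $R\le R_0$, the maximum of $w$ on $[t_1-R^2,t_1]\times[x_1-R,x_1+R]$ is at least $\mu R^2$.
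\end{itemize}
\end{lem}

\begin{proof}
We translate $(t_1,x_1)$ to the origin and assume that $F(0)=0$.

(i) By (P1), $\Theta$ is finite. Let $R\le R_0$, $|t|\le R^2$ and $|x|\le R$. By (P2),
$$
w(t,x)\le\int g(t+2R^2,x-y)\,w(-2R^2,y)\,dy,\qquad \int g(2R^2,y)\,w(-2R^2,y)\,dy\le2AR^2 .
$$
Since $w(-2R^2,y)\le\Theta(R)(2R^2+y^2)$, there is an absolute constant $k$ such that the region $|y|>kR$ contributes at most $\frac12\Theta(R)R^2$ to the first integral. For $|y|\le kR$, the first kernel is at most $C$ times the second one. Hence $R^{-2}\mathrm M(R)\le\frac12\Theta(R)+CA$ for all $R\le R_0$. As $\Theta$ is non-increasing, we get $\Theta(R)\le\max(\Theta(R_0),\frac12\Theta(R)+CA)$, and (i) follows.

(ii) By continuity we may assume that $w(0,0)>0$. The function $\psi=w+F-\mu(t+x^2)$ is caloric on $\{w>0\}$ and positive at the origin. On the rectangle it satisfies $\psi\le w-\mu(|t|+x^2)$, so that $\psi\le0$ where $w=0$. By the maximum principle, $\psi>0$ at some point of the rectangle with $t=-R^2$ or $|x|=R$. At this point $w\ge\mu R^2$.
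\end{proof}

Let $\mathcal D$ be the set of $t\in(0,T)$ at which $F$ has a finite and positive derivative. The absolutely continuous part of $\omega_L$ is concentrated on $\mathcal D$. The following proposition is the key step. It shows in particular that the classical formula $F'=\frac12\partial_xu$ holds at every point of $\mathcal D$, however irregular the barrier is.

\begin{prop}\label{blowup}
Let $t_0\in\mathcal D$ and $m=F'(t_0)$. Then
\begin{equation}\label{cone}
\limsup_{s\to t_0}\frac{L(s)-L(t_0)}{|s-t_0|^{1/2}}\le0 .
\end{equation}
Moreover, at the point $(s,L(t_0)+y)$ one has, as $y\downarrow0$ and uniformly in $|s-t_0|\le y^2$,
\begin{equation}\label{flux}
u/y\to2m,\qquad\partial_xu\to2m,\qquad y\,\partial_x^2u\to0 .
\end{equation}
\end{prop}

\begin{proof}
For $r>0$, define the admissible pair
$$
w_r(t,x)=r^{-2}w(t_0+r^2t,L(t_0)+rx),\qquad F_r(t)=r^{-2}\big(F(t_0+r^2t)-F(t_0)\big).
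$$
As $r\downarrow0$, $F_r(t)\to mt$ locally uniformly. We prove that $w_r(t,x)\to mx_+^2$ locally uniformly on $\R^2$. This is enough. Indeed, any compact subset of $\{x>0\}$ then lies in $\{w_r>0\}$ for small $r$, which gives \eqref{cone}. On $\{x>0\}$ the caloric functions $w_r+F_r$ converge locally with all their derivatives, which gives \eqref{flux}.

\smallskip
\noindent\textit{Step 1: Compactness.} Lemma \ref{growth} (i) gives $w_r(t,x)\le C(|t|+x^2)$, with $C$ independent of $r$. Fix $\eps>0$ and $s\in\R$. For $t\in[s+\eps,s+3\eps]$, the functions $P_{t-s}w_r(s,\cdot)(x)$ are locally bounded and equicontinuous in $(t,x)$, and by (P2) they differ from $w_r$ by at most $3m\eps+o(1)$. Hence every sequence $r_n\downarrow0$ has a subsequence along which $w_r$ converges locally uniformly. If $\bar w$ is such a limit, the pair $(\bar w,mt)$ is admissible on $\R^2$. By Lemma \ref{growth} (ii), applied to $(w,F)$ with $\mu=m/4$, we have
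\begin{equation}\label{limit:bounds}
\bar w(t,x)\le C(|t|+x^2),\qquad \max_{[-R^2,0]\times[-R,R]}\bar w\ge\frac m4R^2\quad\text{for all }R>0 .
\end{equation}

\smallskip
\noindent\textit{Step 2: A lower bound for the killed density.} The function $m(-t)_+$ has all the properties obtained so far, and the purpose of this step is to exclude it. Let $\Q$ be the law of the Brownian bridge from $(0,x_0)$ to $(t_0,L(t_0))$. For $0<r<\sqrt{t_0}$, set
$$
p(r)=\int g(r^2,y)\,u(t_0-r^2,L(t_0)+y)\,dy=g(t_0,L(t_0)-x_0)\,\Q(\tau_L>t_0-r^2).
$$
The function $p$ is positive, continuous and non-decreasing. An integration by parts gives
\begin{equation}\label{p:formula}
\frac{p(r\sqrt h)}{r}=\int\frac yh\,g(h,y)\,w_r(-h,y)\,dy .
\end{equation}
We claim that there is $\eps\in(0,\sqrt{t_0})$ such that
\begin{equation}\label{claim}
r\le\eps\ \text{ and }\ p(r)\le\eps r\qquad\Longrightarrow\qquad p(r/2)\ge p(r)/2 .
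\end{equation}
Otherwise, there is a sequence $r_n\downarrow0$ with $p(r_n)/r_n\to0$, $p(r_n/2)<p(r_n)/2$ and $w_{r_n}\to\bar w$. By \eqref{p:formula} and the monotonicity of $p$, we get $\int y\,g(h,y)\bar w(-h,y)\,dy=0$ for $0<h\le1$. The non-decreasing function $\bar w(-h,\cdot)$ is therefore a constant. This constant is non-decreasing in $h$ by (P2), so it is at least $mh/4$ by \eqref{limit:bounds}. Hence, for every $k$ and all large $n$, we have $w_{r_n}(t,-k)>0$ for $-1\le t\le-\frac14$. This means that
$$
L<L(t_0)-kr_n\qquad\text{on } J_n=[t_0-r_n^2,\,t_0-r_n^2/4].
$$
It follows that $\Q(B>L\text{ on }J_n)\to1$. The covariance of the Brownian bridge is non-negative, so increasing events are positively correlated by Pitt's theorem \cite{Pit82} and time discretization. Thus $p(r_n/2)\ge p(r_n)\,\Q(B>L\text{ on }J_n)$, which is a contradiction for large $n$. This proves \eqref{claim}.

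Let $c=\min(\eps,p(\eps)/\eps)$, and suppose that $p(\rho)<c\rho$ for some $\rho<\eps$. Let $r$ be the smallest number in $(\rho,\eps]$ with $p(r)=cr$. By \eqref{claim}, $p(r/2)\ge cr/2$. This forces $r/2<\rho$, whence $p(\rho)\ge cr/2$. In all cases,
\begin{equation}\label{p:lower}
p(\rho)\ge c\rho/2,\qquad0<\rho\le\eps .
\end{equation}

\smallskip
\noindent\textit{Step 3: The zero set of a limit.} Let $\bar w$ be any limit, let $h>0$ and put $v(y)=h^{-1}\bar w(-h,y\sqrt h)$. By \eqref{limit:bounds}, \eqref{p:formula} and \eqref{p:lower},
$$
v(y)\le C(1+y^2),\qquad\int_0^\infty y\,g(1,y)\big(v(y)-v(-y)\big)\,dy\ge c/2 .
$$
Since $v$ is non-decreasing, there is $k$, independent of $h$, such that $v(k)-v(-k)\ge c/4$. As $v(k)\le C(1+k^2)$, the ratio $v(-k)/v(k)$ is bounded away from $1$. By log-concavity, $v$ tends to $0$ at $-\infty$ at an exponential rate that does not depend on $h$. In particular, for some $k_1$,
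\begin{equation}\label{small}
\bar w(-h,x)\le mh/10\qquad\text{for all } h>0\text{ and }x\le-k_1\sqrt h .
\end{equation}
Put $k_2=2k_1+1$. Suppose that $\bar w(-h,x)>0$ for some $x\le-k_2\sqrt h$. Lemma \ref{growth} (ii), with $\mu=m/2$ and $R=\sqrt h$, then provides $h'\in[h,2h]$ and $x'\le-k_1\sqrt{h'}$ such that $\bar w(-h',x')\ge mh/2$. This contradicts \eqref{small}. Hence
\begin{equation}\label{zero:set}
\bar w(-h,x)=0\qquad\text{for all } h>0\text{ and }x\le-k_2\sqrt h .
\end{equation}

\smallskip
\noindent\textit{Step 4: Identification of the limit.} We apply Lemma \ref{growth} (i) at an arbitrary zero of $\bar w$ and let $R_0\to\infty$. By \eqref{limit:bounds}, this shows that $\bar w\le C\rho^2$ within distance $\rho$ of the zero set, with a uniform constant. Let $(t',x')$ be a point at distance $\rho>0$ from the zero set. In the open ball of radius $\rho$ around it, $\bar w+m(t-t')$ is caloric and bounded by $C\rho^2$. The interior estimates give $|\partial_t\bar w(t',x')|\le C$. Thus $\bar w$ is Lipschitz continuous in $t$, uniformly on $\R^2$.

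For $s\in\R$, consider the bounded continuous function $Z(t,x)=(\bar w(t+s,x)-\bar w(t,x))_+$. On $\{Z>0\}$, the function $\bar w(t+s,x)+mt$ is caloric by (P3), while $\bar w(t,x)+mt$ is supercaloric by (P2). Hence $Z$ is subcaloric on $\{Z>0\}$, and therefore on $\R^2$. Consequently $Z(t,x)\le P_hZ(t-h,\cdot)(x)$. Letting $h\to\infty$ and using \eqref{zero:set}, we obtain $Z(t,x)\le\Phi(k_2)\sup Z$. Hence $Z=0$.

As $s$ is arbitrary, $\bar w$ does not depend on $t$. By (P2), $0\le\bar w''\le2m$, so that $\bar w$ is of class $C^1$. By (P3), $\bar w''=2m$ on $\{\bar w>0\}$. Together with (P1) and \eqref{limit:bounds}, this gives $\bar w=mx_+^2$.
\end{proof}

\subsection{The Lebesgue decomposition of the hitting law}\label{sec:energy}
We now pass from the pointwise information of Proposition \ref{blowup} to an integral estimate.

\begin{prop}\label{necessary}
Let $\gamma$ be a H\"older barrier. Then $\mathcal I_\gamma(t)<\infty$ for almost every $t\in\mathcal D\cap\{L=\gamma\}$.
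\end{prop}

\begin{proof}
Let $\mathcal D_n$ be the Borel set of those $t\in\mathcal D$ for which the region
$$
\Gamma(t)=\{(s,L(t)+y):\ 0<y\le1/n,\ |s-t|\le y^2\}
$$
is contained in $\Omega$ and the inequalities
\begin{equation}\label{cone:bounds}
y/n\le u\le ny,\qquad1/n\le u_x\le n,\qquad|u_{xx}|\le n/y
\end{equation}
hold on it. In this proof, subscripts $t$ and $x$ denote derivatives. By Proposition \ref{blowup}, the sets $\mathcal D_n$ cover $\mathcal D$. It is thus enough to prove that $\int_E\mathcal I_\gamma(t)\,dt<\infty$ for a nonempty compact set $E\subset\mathcal D_n\cap\{L=\gamma\}$. We may also assume that $E$ lies in the interior of a compact interval $I\subset(0,T)$ such that $|I|^{1/2}$ and the oscillation of $L$ on $I$ are at most $1/(4n)$. Constants may depend on $n$ and on the H\"older constant $M$ of $\gamma$.

\smallskip
\noindent\textit{Step 1: An energy estimate.} Since $u$ is caloric in $\Omega$, a direct computation gives
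\begin{equation}\label{identity}
u\,u_{xx}^2=\partial_x\big(u\,u_xu_{xx}-\tfrac16u_x^3\big)-\partial_t\big(u\,u_x^2\big).
\end{equation}
For small $\eps\ge0$, put
$$
\psi_\eps(s)=\min_{t\in E}\big\{L(t)+(|s-t|+\eps)^{1/2}\big\},\qquad D_\eps=\big\{(s,x):\ s\in I,\ \psi_\eps(s)<x<\min_IL+1/n\big\}.
$$
Let $\eps>0$, so that $\psi_\eps$ is Lipschitz continuous. If $t$ achieves the minimum for $s$, the section of $\overline{D_\eps}$ at time $s$ lies in $\Gamma(t)$. By \eqref{cone:bounds}, both expressions in parentheses in \eqref{identity} are bounded by $C$ on $\overline{D_\eps}$. Moreover, with $y=(|s-t|+\eps)^{1/2}$, we have $u(s,\psi_\eps(s))\le ny$, and $|\psi_\eps'(s)|\le1/(2y)$ whenever this derivative exists. Hence $u\,u_x^2|\psi_\eps'|\le C$ almost everywhere on the graph of $\psi_\eps$. When \eqref{identity} is integrated over $D_\eps$, all boundary terms are therefore bounded independently of $\eps$. By monotone convergence,
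\begin{equation}\label{energy}
\iint_{D_0}u\,u_{xx}^2\,dx\,ds<\infty .
\end{equation}

\smallskip
\noindent\textit{Step 2: An approximation of the barrier.} Let $d(s)$ be the Euclidean distance from $s$ to $E$, let $A=2M+2$, and let
$$
\mathcal S=\big\{(s,\gamma(s)+\rho):\ s\in I,\ A\sqrt{d(s)}<\rho<1/(4n)\big\}.
$$
Take such a point, and let $s^*\in E$ be nearest to $s$. The height of the point above $L(s^*)=\gamma(s^*)$ lies between $\rho/2$ and $3\rho/2$. Hence the point belongs to $\Gamma(s^*)\cap D_0$. In particular, \eqref{cone:bounds} holds on $\mathcal S$ with $\rho$ in place of $y$, up to a factor $2$. Define
$$
\beta(s,\rho)=\rho\,\big(|u_{xx}|\I_{\mathcal S}\big)(s,\gamma(s)+\rho),\qquad H(s,y)=\int_0^y\beta(s,\rho)\,d\rho .
$$
By Hardy's inequality and \eqref{energy},
\begin{equation}\label{hardy}
\int_\R\int_0^\infty H(s,y)^2\,\frac{dy}{y^3}\,ds\le\int_\R\int_0^\infty\beta(s,\rho)^2\,\frac{d\rho}\rho\,ds<\infty .
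\end{equation}
We approximate the barrier by the function $\ell=x-u/u_x$, which is the point where the tangent to $u(s,\cdot)$ at $x$ vanishes. It satisfies
$$
\ell_x=\frac{u\,u_{xx}}{u_x^2},\qquad\ell_t-\tfrac12\ell_{xx}=-\frac{u_{xx}}{u_x}(1-\ell_x).
$$
Consequently, at the point $(s,\gamma(s)+\rho)$ of $\mathcal S$,
\begin{equation}\label{ell}
|\ell-\gamma(s)|\le C\rho,\qquad|\ell_x|\le C\beta(s,\rho),\qquad|\ell_t-\tfrac12\ell_{xx}|\le C\beta(s,\rho)/\rho .
\end{equation}
We use the first bound as $\rho\downarrow A\sqrt{d(s)}$ and integrate the second one. This gives, on $\mathcal S$,
\begin{equation}\label{ell:gamma}
|\ell(s,\gamma(s)+\rho)-\gamma(s)|\le C\sqrt{d(s)}+CH(s,\rho).
\end{equation}

\smallskip
\noindent\textit{Step 3: Increments of $\gamma$.} Let $t\in E$, $0<h\le h_0$ and $y=4A\sqrt h$. If $h_0$ is small enough, independently of $t$, the rectangle $[t-h,t+h]\times[\gamma(t)+y,\gamma(t)+2y]$ lies in $\mathcal S$, and $y/2\le\rho\le3y$ on it. Choose a smooth probability density $\chi$ supported in $(\gamma(t)+y,\gamma(t)+2y)$, with $\chi\le C/y$ and $|\chi'|\le C/y^2$. Put $\bar\ell(s)=\int\ell(s,x)\chi(x)\,dx$. By \eqref{ell:gamma}, \eqref{ell} and one integration by parts,
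$$
|\bar\ell(s)-\gamma(s)|\le C\sqrt{d(s)}+CH(s,3y),\qquad|\bar\ell'(s)|\le\frac ChH(s,3y),\qquad|s-t|\le h .
$$
Therefore
$$
|\gamma(t\pm h)-\gamma(t)|\le C\Big(\sqrt{d(t\pm h)}+H(t\pm h,3y)+H(t,3y)+\frac1h\int_{t-h}^{t+h}H(s,3y)\,ds\Big).
$$
We square this inequality and integrate it over $t\in E$, using Jensen's inequality for the last term. We then integrate against $h^{-2}dh$ and obtain
$$
\int_E\int_{|s-t|\le h_0}\frac{|\gamma(s)-\gamma(t)|^2}{|s-t|^2}\,ds\,dt\le C\int_{\{0<d\le h_0\}}d(s)\int_E\frac{dt}{|s-t|^2}\,ds+C\int_\R\int_0^\infty H(s,y)^2\,\frac{dy}{y^3}\,ds .
$$
The first term on the right is finite because $\int_E|s-t|^{-2}dt\le2/d(s)$. The second one is finite by \eqref{hardy}. Since $\gamma$ is bounded, the region $|s-t|>h_0$ gives a bounded contribution to $\mathcal I_\gamma(t)$.
\end{proof}

We can now state the main result of this section.

\begin{theorem}\label{main:density}
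Assume that \textbf{(H)} holds. Let $L:[0,T]\to\R$ be any continuous function with $L(0)<x_0$, and let $\mathcal R(L)$ be given by \eqref{def:R}. Then, on $(0,T)$,
$$
\P(\tau_L\in dt)=p_L(t)\,\I_{\mathcal R(L)}(t)\,dt+\nu(dt),
$$
where $p_L>0$ on $\mathcal R(L)$, the measure $\nu$ is singular with respect to Lebesgue measure, and $\nu(\mathcal R(L))=0$.

In particular, $\tau_L$ has a density on $(0,T)$ if and only if $\P(\tau_L\in(0,T)\setminus\mathcal R(L))=0$, and its law is purely singular on $(0,T)$ if and only if $\mathcal R(L)$ has Lebesgue measure zero.
\end{theorem}

\begin{proof}
Put $\tilde L=\Lambda\circ L$ and $\gamma_M=\Lambda\circ L_M$. By Section \ref{sec:reduction}, the law of $\tau_L$ on $(0,T)$ is equivalent to $\omega_{\tilde L}$. Each $\gamma_M$ is a H\"older barrier above $\tilde L$. Since $\Lambda$ is bi-Lipschitz,
$$
\mathcal R(L)=\bigcup_{M\in\N}\{t\in(0,T):\ \gamma_M(t)=\tilde L(t),\ \mathcal I_{\gamma_M}(t)<\infty\}.
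$$
By Proposition \ref{sufficient}, $\omega_{\tilde L}$ is equivalent to Lebesgue measure on this set.

Let $\mathcal D$ now refer to the barrier $\tilde L$, and let $t\in\mathcal D$. By \eqref{cone}, and since $\Lambda^{-1}$ is increasing and Lipschitz continuous, there is $M$ such that $L(s)\le L(t)+M|s-t|^{1/2}$ for all $s\in[0,T]$. This means that $\gamma_M(t)=\tilde L(t)$. Proposition \ref{necessary} then shows that almost every point of $\mathcal D$ belongs to $\mathcal R(L)$. Hence the absolutely continuous part of $\omega_{\tilde L}$ gives no mass to the complement of $\mathcal R(L)$.
\end{proof}

\begin{remark}
The Lipschitz continuity of $\sigma$ is used only in Section \ref{sec:reduction}. For a merely H\"older continuous $\sigma$, which is allowed in \cite{FKL16} when the barrier is constant, this reduction is not available and we do not claim the result.
\end{remark}

\subsection{Applications}\label{sec:appli}
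In this subsection the assumptions of Theorem \ref{main:density} are in force. The event $\{\tau_L\le t\}$ involves only the past of the barrier, whereas \eqref{def:R} treats the past and the future alike. This has the following immediate consequence.

\begin{corol}
Up to a Lebesgue null set, the set on which the absolutely continuous part of the law of $\tau_L$ has a positive density does not depend on $b$, $\sigma$ and $x_0$. If $L$ is replaced by $L(T-\cdot)$, with any starting point above $L(T)$, this set is replaced by its image under $t\mapsto T-t$.
\end{corol}

For H\"older barriers the envelope \eqref{envelope} is not needed, as one sees by taking $\gamma=\tilde L$ in Propositions \ref{sufficient} and \ref{necessary}.

\begin{corol}
If $L$ is $\frac12$-H\"older, Theorem \ref{main:density} holds with $\{t\in(0,T):\mathcal I_L(t)<\infty\}$ in place of $\mathcal R(L)$.
\end{corol}

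The last application covers all continuous monotone barriers.

\begin{corol}
If $L$ is continuous and of bounded variation, then the absolutely continuous part of the law of $\tau_L$ has a positive density almost everywhere on $(0,T)$. The singular part is carried by a set of times of Euclidean Hausdorff dimension at most $\frac12$.
\end{corol}

\begin{proof}
Let $\alpha\in(\frac12,1)$. Suppose that $t\in(0,T)$ satisfies $|L(s)-L(t)|\le C|s-t|^\alpha$ for all $s$. For $M\ge CT^{\alpha-1/2}$, the subadditivity of $h\mapsto h^\alpha$ gives $L(s)\le L_M(s)\le L(t)+C|s-t|^\alpha$. Hence $t\in\mathcal R(L)$. If $\mu$ is the total variation measure of $L$, every $t\in(0,T)\setminus\mathcal R(L)$ thus satisfies $\limsup_{h\downarrow0}h^{-\alpha}\mu([t-h,t+h])=\infty$. By Vitali's covering lemma, these points form a set of dimension at most $\alpha$. It remains to let $\alpha\downarrow\frac12$ and to apply Theorem \ref{main:density}.
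\end{proof}

\section{Dimension of the joint law for a closed barrier}\label{sec:dimension}

We now consider the hitting time together with the hitting position. We first check that a continuous barrier cannot produce a law of larger dimension than a constant one. We then construct a compact barrier that does.

\subsection{An upper bound for continuous barriers}

\begin{prop}\label{graph}
For every continuous barrier $L$, there is a Borel set $G\subset\R^2$ with $\dim G\le2$ such that $(\tau_L,X_{\tau_L})\in G$ almost surely on $\{\tau_L\le T\}$.
\end{prop}

\begin{proof}
Let $0<\alpha<\frac12$. The paths are $\alpha$-H\"older, they lie above $L$ before $\tau_L$, and they touch $L$ at $\tau_L$. Hence, almost surely on $\{\tau_L\le T\}$, the time $\tau_L$ belongs to one of the closed sets
$$
G_n=\{t\in[0,T]:\ L(s)\le L(t)+n(t-s)^\alpha\text{ for all }0\le s\le t\}.
$$
Divide $[0,T]$ into consecutive intervals $I_j$ of length $h\le1$. If $I_j$ meets $G_n$, let $a_j$ and $b_j$ be the infimum and the supremum of $L$ on $I_j\cap G_n$. For two successive indices $j<j'$ of this kind, we have $b_j-a_{j'}\le2n(j'-j)h^\alpha$. Summing these inequalities gives $\sum_j(b_j-a_j)\le Ch^{\alpha-1}$. The graph of $L$ over $G_n$ is therefore covered by $Ch^{\alpha-3/2}$ balls of radius $\sqrt h$, and its dimension is at most $3-2\alpha$. We take the union over $n$, and then the intersection over a sequence $\alpha\uparrow\frac12$.
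\end{proof}

This proof applies without change to the solution of \eqref{sde}.

\subsection{A threshold with gaps}\label{sec:gaps}
The function $y_+$ is a stationary density for Brownian motion killed at the threshold $y=0$. Suppose that this threshold is removed for $0<t<1$. The density becomes $y_++\phi(t,y)$, where $\phi$ is even in $y$ and is defined as follows. For $t\le0$, $\phi=0$. For $0<t\le1$,
$$
\phi(t,y)=\E\big[(W_t-|y|)_+\big],\qquad\text{so that}\qquad\partial_y\phi(t,0+)=-\tfrac12,\qquad\phi(t,0)\le\tfrac12 .
$$
For $t>1$, $\phi$ is the bounded caloric function on each half-line that starts from $\phi(1,\cdot)$ and vanishes at $y=0$. Thus $\phi$ is non-negative, and caloric for $y\ne0$. In Lemma \ref{entropy} we show that, for $s>0$,
\begin{equation}\label{f}
\partial_y\phi(1+s,0+)=f(s):=\frac1\pi\Big(\frac1{\sqrt s}-\arctan\frac1{\sqrt s}\Big),\qquad\phi(1+s,y)\le f(s)|y|,
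\end{equation}
and that there is $q\in(1,2)$, fixed from now on, such that
\begin{equation}\label{gain}
\mathcal J(q):=\int_0^\infty\big((1+f(s))^q-1+f(s)^q\big)\,ds<1 .
\end{equation}
Note that $f$ is decreasing and that $f(s)\le\min(s^{-1/2},s^{-3/2}/3)/\pi$.

After the gap, the slope of the density is $1+f$ on one side of the threshold and $f$ on the other side. Since one unit of time has been removed, \eqref{gain} says that the gap decreases the integral of the $q$-th power of the slope, provided that the two sides are counted separately. To keep the two sides apart during the iteration, we never remove any part of the barrier. Instead, we put a threshold with many gaps in front of the existing one.

Let $S\ge4$ and $N$ be integers, and set
$$
\eps=S^{-3/2},\qquad\lambda=1/\eps,\qquad t_j=\eps^{-4}+j(S+1),\qquad R=\sqrt{t_N},\qquad\Sigma=[0,R^2]\setminus\bigcup_{j=0}^{N-1}(t_j,t_j+1).
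$$
We assume that $N$ is so large that $R\ge2\lambda^2$. The components of $\Sigma\times\{\lambda\}$ are called the \emph{slits}, and their initial points are called the \emph{tips}. On $\Sigma$ without the times of the tips, define
$$
m(t)=\eps+\lambda t^{-1/2}\quad\text{for }0<t\le t_0,\qquad m(t_j+1+s)=(1+6\eps)f(s)+3\eps\quad\text{for }0<s\le S .
$$
Let also $m_0(t)=1$ for $t<t_0$ and $m_0(t)=2\eps$ for $t\ge t_0$.

\begin{lem}\label{comparison}
Let $v$ be caloric on $(0,R^2)\times(0,R)$ outside the slits, and satisfy $0\le v(t,x)\le x$. Assume that $v$ tends to $0$ at every point of a slit other than its endpoints. Then, for $0<y\le1$ and $0<t<R^2$,
$$
v(t,y)\le m_0(t)\,y,
$$
and, whenever $m(t)$ is defined,
$$
v(t,\lambda+y)\le(1+m(t))\,y,\qquad v(t,\lambda-y)\le m(t)\,y .
$$
\end{lem}

\begin{proof}
Let $\zeta(t,y)=2\Phi(|y|/\sqrt t)-1$. This function is caloric for $y\neq0$, tends to $1$ there as $t\downarrow0$, and is at most $|y|/\sqrt t$. Define
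$$
U(t,\lambda+y)=y_++\eps|y|+\lambda\zeta(t,y)+(1+6\eps)\sum_{j=0}^{N-1}\phi(t-t_j,y).
$$
Then $U$ is non-negative, and caloric outside the line $x=\lambda$. For $t\ge t_j$, we have $\lambda t^{-1/2}\le\eps$ and
\begin{equation}\label{earlier:gaps}
\sum_{i<j}f(t-t_i-1)\le\frac1{3\pi}\sum_{k\ge1}(kS)^{-3/2}\le\frac\eps3 .
\end{equation}
Since $1+6\eps\le2$, the jump of $\partial_xU$ across $x=\lambda$ during the gap $(t_j,t_j+1)$ is at most
$$
1+2\eps+2\eps+\tfrac43\eps-(1+6\eps)<0 .
$$
So $U$ is supercaloric outside the slits. Moreover $U\ge x$ at $t=0$ for $x\ne\lambda$. The same inequality holds at $x=0$, and at $x=R$ because $\eps(R-\lambda)\ge\lambda$. The maximum principle gives $v\le U$. The two bounds near the slits now follow from \eqref{f} and \eqref{earlier:gaps}.

Furthermore $v\le U\le1$ on the line $x=\lambda$. The maximum principle in the strip $0<x<\lambda$ then gives $v(t,x)\le x/\lambda+\lambda\zeta(t,x)$, which is at most $2\eps x$ for $t\ge t_0$. For $t<t_0$ we use $v\le x$.
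\end{proof}

We now choose the parameters. On $(t_j+1,t_{j+1}]$ we have $0\le m-f\le6\eps(1+f)$. Since $f^q$ is integrable, the mean value theorem gives
$$
\int_{t_j+1}^{t_{j+1}}\big((1+m)^q+m^q\big)\,dt+\int_{t_j}^{t_{j+1}}m_0^q\,dt\le S+\mathcal J(q)+C\eps S,
$$
where $C$ depends only on $q$. As $\eps S=S^{-1/2}$, inequality \eqref{gain} allows us to fix $S$ so that the right-hand side is strictly less than $S+1=t_{j+1}-t_j$. The same integrals over $(0,t_0)$ are finite because $q<2$, and they do not depend on $N$. Hence we can fix $N$ so large that
\begin{equation}\label{total}
\int_\Sigma\big((1+m)^q+m^q\big)\,dt+\int_0^{R^2}m_0^q\,dt<R^2 .
\end{equation}

\subsection{Construction of the barrier and dimension of its hitting law}
A \emph{cell} of size $r_Q=r$ is a rectangle
$$
Q=\{(t,z\pm y):\ t\in I_Q,\ 0\le y\le r\},
$$
where $I_Q$ is a compact interval of length $r^2$ and the sign is fixed. The segment $I_Q\times\{z\}$ is the \emph{base} of $Q$, and $y$ is the \emph{height} of a point of $Q$. We attach to the model cell $[0,R^2]\times[0,R]$ a countable family of cells, called its \emph{children}, with weights $\alpha_Q$.
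\begin{itemize}
\item Divide $[0,t_0]$ and $[t_0,R^2]$ into finitely many intervals $J$ of length at most $1$. On each base $J\times\{0\}$ we place one child, on the side $x\ge0$. Its weight is the value of $m_0$ in the interior of $J$.
\item Let $0<\vartheta\le R^{-2}$. Divide each component $[a,a']$ of $\Sigma$ into intervals $J$ by the points $a+(a'-a)(1-\vartheta)^k$, $k\ge0$. On each base $J\times\{\lambda\}$ we place two children. The one on the side $x\ge\lambda$ has weight $1+\max_Jm$, and the other one has weight $\max_Jm$.
\end{itemize}
The children have size at most $1$ and lie in $\{0\le x\le R/2\}$. Their interiors are disjoint and avoid the slits, and they accumulate only at the tips.

The function $m$ decreases on each component of $\Sigma$, so that $\max_Jm\le m(a+(1-\vartheta)(t-a))$ for $t\in J$. Therefore $\sum\alpha_Q^qr_Q^2$ is at most $(1-\vartheta)^{-1}$ times the left-hand side of \eqref{total}. We fix $\vartheta$ so small that this sum is less than $R^2$. Since $\alpha_Q\le C/r_Q$ and the sizes decrease geometrically towards each tip, the sum $\sum\alpha_Q^qr_Q^{2-\eta}$ is finite for $\eta<2-q$. By dominated convergence, there is $\eta>0$ such that
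\begin{equation}\label{kappa}
\kappa:=\sum_{Q\ \mathrm{child}}\alpha_Q^q\,(r_Q/R)^{2-\eta}<1 .
\end{equation}

Every cell is the image of the model cell under a map $(t,x)\mapsto(t'+c^2t,\,z\pm cx)$ that sends base to base. This map defines the slits, the tips and the weighted children of the cell. From now on, we only consider the cell $Q_0=[0,1]\times[0,1]$, with base $[0,1]\times\{0\}$, and its descendants. Let $K_Q$ be the closure of the union of the bases of $Q$ and of its descendants. Our barrier is the compact set
$$
K=K_{Q_0}.
$$
The set $K_Q$ contains the slits of $Q$, and its points have height at most $r_Q/2$. It is the union of the tips of $Q$ and of the sets $K_{Q'}$, where $Q'$ runs over the children of $Q$.

Let $B$ start from $2$ at time $0$, and let $\tau=\tau_K$. Choose $a_0$ such that $g(t,2-y)-g(t,2+y)\le a_0y$ for $0<t\le1$ and $0\le y\le1$. Put $a_{Q_0}=a_0$, and $a_{Q'}=a_Q\alpha_{Q'}$ when $Q'$ is a child of $Q$. By \eqref{kappa},
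\begin{equation}\label{summable}
\sum_Qa_Q^q\,r_Q^{2-\eta}=a_0^q\sum_{k\ge0}\kappa^k<\infty .
\end{equation}
Finally, let $A_Q$ be the event that $\tau$ is interior to $I_Q$, that $(\tau,B_\tau)\in K_Q$, and that $(t,B_t)$ is interior to $Q$ for all $t<\tau$ close enough to $\tau$.

\begin{lem}\label{cells}
\begin{itemize}
\item[(i)] There is a constant $C$ such that $\P(A_Q)\le Ca_Qr_Q^2$ for every cell $Q$.
\item[(ii)] Almost surely on $\{\tau<\infty\}$, there is an infinite sequence of cells $Q_0,Q_1,\dots$, each a child of the preceding one, such that all the events $A_{Q_k}$ occur.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $u_Q$ be the density of Brownian motion killed on the base of $Q_0$ and on the slits of the strict ancestors of $Q$. These are finitely many segments of $K$, and none of them meets the interior of $Q$. We claim that $u_Q\le a_Qy$ in the interior of $Q$, where $y$ is the height. This holds for $Q_0$ by the choice of $a_0$. Assume that it holds for $Q$, and let $Q'$ be a child of $Q$. Then $u_{Q'}\le u_Q\le a_Qy$. Inside $Q$, the function $u_{Q'}$ is caloric outside the slits of $Q$, and it tends to $0$ at their inner points. After rescaling $Q$ to the model cell, Lemma \ref{comparison} gives the claim for $Q'$.

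It follows that the density $u$ of Brownian motion killed on $K$ satisfies $u\le a_Qy$ in the interior of $Q$. Write $I_Q=[s_0,s_1]$ and $r=r_Q$, and let $Y_t$ be the signed height of $B_t$ with respect to $Q$. Choose a smooth function $\chi$ on $[0,\infty)$ with values in $[0,1]$, equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$, with $|\chi''|\le C/r^2$. During $I_Q$, the process $Y$ cannot vanish before $\tau$. Hence, for $s_0<s<s_1$, It\^o's formula gives
$$
\P(A_Q,\ \tau>s)\le\E\big[\chi(Y_{\tau\wedge s_1})\I_{\{\tau>s,\,Y_s>0\}}\big]\le\int_0^ra_Qy\,dy+\frac12\int_s^{s_1}\!\!\int_0^r|\chi''(y)|\,a_Qy\,dy\,dt\le Ca_Qr^2 .
$$
We conclude by letting $s\downarrow s_0$.

(ii) At most $6^k$ cells of generation $k$ are present at a given time. Their size is at most $R^{-k}$, and $R>6$. As there are only countably many tips, every time section of $K$ is Lebesgue null, and $\P(\tau=t)=0$ for every finite $t$. We may thus assume that $\tau$ is neither the time of a tip nor an endpoint of an interval $I_Q$.

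If $\tau<\infty$, then $A_{Q_0}$ occurs. Suppose that $A_Q$ occurs. Then $(\tau,B_\tau)\in K_{Q'}$ for some child $Q'$ of $Q$. If this point is not on the base of $Q'$, it is interior to $Q'$, and $A_{Q'}$ occurs. If it is on the base, the path stays on one side of this base just before $\tau$, because the base is contained in $K$. When the base lies on a slit of $Q$, it carries a child on each side. When it lies on the base of $Q$, the path is on the side of $Q'$, since $A_Q$ occurs. In every case $A_{Q''}$ occurs for some child $Q''$ of $Q$.
\end{proof}

\begin{theorem}\label{main:dimension}
There is an absolute constant $\delta>0$ with the following property. Assume that \textbf{(H)} holds and let $x_0\in\R$. Then there is a compact set $K\subset[0,1]\times\R$ such that $\P(\tau_K<\infty)>0$ and
$$
\P\big(\tau_K<\infty,\ (\tau_K,X_{\tau_K})\in G\big)=0\qquad\text{for every Borel set } G\text{ with }\dim G<2+\delta .
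$$
\end{theorem}

\begin{proof}
Bi-Lipschitz changes of the space variable preserve the dimension. By Section \ref{sec:reduction}, it is therefore enough to treat Brownian motion started from $2$ and the set $K$ constructed above. Since $K$ contains $[0,1]\times\{0\}$, we have $\P(\tau<\infty)>0$.

Put $\delta=\eta/(q-1)$, and call a cell \emph{heavy} if $a_Q>r_Q^\delta$. A heavy cell satisfies $a_Qr_Q^2\le a_Q^qr_Q^{2-\eta}$. By Lemma \ref{cells} (i), \eqref{summable} and the Borel--Cantelli lemma, almost surely $A_Q$ occurs for only finitely many heavy cells. Let $\mathcal A_k$ be the event that $\tau<\infty$ and that $A_Q$ occurs for no heavy cell of size at most $1/k$. These events increase to $\{\tau<\infty\}$, up to a null set.

Let $\mathcal B$ be a ball of radius $\rho\le1/k$, where $k\ge2$. Suppose that $\mathcal A_k$ occurs and that $(\tau,B_\tau)\in\mathcal B$. In the sequence of Lemma \ref{cells} (ii), consider the first cell of size at most $\rho$. It is not heavy and it meets $\mathcal B$. Its parent has size greater than $\rho$ and also meets $\mathcal B$.

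We count the possible parents. Each of them contains a cell of size $\rho$ that lies in the ball concentric with $\mathcal B$ of radius $3\rho$. Cells of the same generation have disjoint interiors, so each generation contains at most $C$ possible parents. Only $C\log(1/\rho)$ generations contain cells of size greater than $\rho$. For a given parent, the children of size at most $\rho$ that meet $\mathcal B$ are located within a time interval of length $4\rho^2$, so that they satisfy $\sum r_Q^2\le12\rho^2$. Summing the bound of Lemma \ref{cells} (i) over those that are not heavy, we obtain
\begin{equation}\label{frostman}
\P\big(\mathcal A_k,\ (\tau,B_\tau)\in\mathcal B\big)\le C\rho^{2+\delta}\log(1/\rho).
\end{equation}
If $\dim G<2+\delta$, then $G$ can be covered by small balls for which the sum of the right-hand sides is arbitrarily small. Hence $\P(\mathcal A_k,\,(\tau,B_\tau)\in G)=0$, and we let $k\to\infty$.
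\end{proof}

\subsection{Applications}
After a time reversal, the caloric measure of a domain of $\R\times\R^n$ is the law of the point at which space-time Brownian motion leaves it. The boundary of a smooth cylinder has parabolic dimension $n+1$.

\begin{corol}
For every $n\ge1$, there is a bounded domain of $\R\times\R^n$ whose caloric measure, for a suitable pole, is not carried by any Borel set of parabolic dimension less than $n+1+\delta$.
\end{corol}

\begin{proof}
Let $B$ be an $n$-dimensional Brownian motion started from $z=(2,0,\dots,0)$, and let $K'=K\times\R^{n-1}$. The hitting time $\tau$ of $K'$ depends only on the first coordinate. Given this coordinate, the other coordinates at time $\tau$ are independent Gaussian variables of variance $\tau$. Hence \eqref{frostman} holds on $\mathcal A_k\cap\{\tau\ge1/k\}$ with the exponent $n+1+\delta$ and a constant depending on $k$. As before, the hitting law of $K'$ charges no set of dimension less than $n+1+\delta$.

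Take the component of $\big((-1,2)\times(-3,3)^n\big)\setminus K'$ that contains $(0,z)$. The restriction to $K'$ of its exit law is not zero, and it is dominated by the hitting law of $K'$. It remains to reverse time.
\end{proof}

\begin{remark}
The constant of \cite{BG25} therefore satisfies $0<\beta_n\le1-\delta$ in every dimension. We have not tried to optimize $\delta$, and the value given by our construction is very small. We do not know the largest possible dimension of the law of $(\tau_K,X_{\tau_K})$, except that it lies strictly between $2$ and $3$.
\end{remark}

\section{Appendix}

\subsection{On an extension of H\"older barriers}

\begin{lem}\label{extension}
Let $\gamma$ be a H\"older barrier, and let $E\subset[0,T]$ be a compact set on which $\mathcal I_\gamma$ is bounded. Then there is a H\"older barrier $\tilde\gamma$ which equals $\gamma$ on $E$ and satisfies \eqref{carleson}.
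\end{lem}

\begin{proof}
We may assume that $E$ is not empty. Let $\tilde\gamma$ be the continuous function that equals $\gamma$ on $E$, is affine on the bounded components of $\R\setminus E$, and is constant on the unbounded ones. If $M$ is the H\"older constant of $\gamma$, that of $\tilde\gamma$ is at most $3M$. Let $d(t)$ be the Euclidean distance from $t$ to $E$, let $t^*\in E$ be a nearest point, and put $k(s,t)=|\tilde\gamma(s)-\tilde\gamma(t)|^2/|s-t|^2$.

If $|s-t|<d(t)$, then $\tilde\gamma$ is affine between $s$ and $t$, with slope at most $Md(t)^{-1/2}$. Together with the H\"older bound, this gives $k(s,t)\le9M^2/d(t)$ for $0<|s-t|\le2d(t)$. The pairs $(s,t)\in I^2$ with $|s-t|\le2d(t)$ thus contribute at most $C|I|$ to the integral in \eqref{carleson}. By symmetry, so do the pairs with $|s-t|\le2d(s)$.

For the remaining pairs we have $|s-t^*|\le\frac32|s-t|$. Since $|\tilde\gamma(s)-\gamma(s)|\le4M\sqrt{d(s)}$ and $|\tilde\gamma(t)-\gamma(t^*)|\le3M\sqrt{d(t)}$, we get
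$$
k(s,t)\le C\Big(\frac{|\gamma(s)-\gamma(t^*)|^2}{|s-t^*|^2}+\frac{d(t)}{|s-t|^2}\I_{\{|s-t|>2d(t)\}}+\frac{d(s)}{|s-t|^2}\I_{\{|s-t|>2d(s)\}}\Big).
$$
The integrals of the first two terms with respect to $s$ are at most $\mathcal I_\gamma(t^*)$ and $1$. The integral of the third term with respect to $t$ is at most $1$. This proves \eqref{carleson}.
\end{proof}

\subsection{On the effect of a single gap}

\begin{lem}\label{entropy}
The function $\phi$ of Section \ref{sec:gaps} satisfies \eqref{f}. Moreover $\mathcal J(1)=1$, and the right derivative of $\mathcal J$ at $1$ is at most $\log(e\pi/12)<0$. In particular \eqref{gain} holds for all $q>1$ close enough to $1$.
\end{lem}

\begin{proof}
For $y>0$ we have $\phi(1,y)=\int_0^\infty\I_{\{y<c\}}\Phi(-c)\,dc$. The method of images then gives
$$
\partial_y\phi(1+s,y)=\int_0^\infty\big(2g(s,y)-g(s,y-c)-g(s,y+c)\big)\Phi(-c)\,dc .
$$
The expression in parentheses equals $\frac1\pi\int_\R e^{-s\xi^2/2}(1-\cos c\xi)\cos(y\xi)\,d\xi$, so it is largest at $y=0$. If $Z_1,Z_2$ are independent standard normal variables, the value of the derivative at $y=0+$ is
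$$
2g(s,0)\,\E[(Z_2)_+]-2\,\P(0<\sqrt s\,Z_1<Z_2)=\frac1{\pi\sqrt s}-\frac1\pi\arctan\frac1{\sqrt s}.
$$
This proves \eqref{f}.

Put $s=\cot^2\theta$ with $0<\theta<\pi/2$. Then $f=(\tan\theta-\theta)/\pi$ and $s\,df=d\theta/\pi$. Let $\Psi(f)$ be either $2f$ or $(1+f)\log(1+f)+f\log f$. In both cases $s\Psi(f(s))$ tends to $0$ as $s\to0$ and as $s\to\infty$, and an integration by parts yields
\begin{equation}\label{parts}
\int_0^\infty\Psi(f(s))\,ds=\frac1\pi\int_0^{\pi/2}\Psi'(f)\,d\theta .
\end{equation}
The first choice of $\Psi$ gives $\mathcal J(1)=1$.

The integrand in \eqref{gain} is convex in $q$ and integrable for $1\le q<2$. By monotone convergence, the right derivative $\mathcal J'(1)$ is the integral \eqref{parts} for the second choice of $\Psi$, for which $\Psi'(f)=2+\log f+\log(1+f)$. With $\theta'=\pi-\theta$ we have $1+f=|\tan\theta'-\theta'|/\pi$. Using $\int_0^\pi\log|\tan\theta|\,d\theta=0$, we find
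$$
\mathcal J'(1)=1+\frac1\pi\int_0^\pi\log\frac{|\tan\theta-\theta|}{\pi}\,d\theta=1-\log\pi+\int_0^1\log\big(1-\pi v\cot\pi v\big)\,dv .
$$
For $0<v<1$, the partial fraction expansion of the cotangent gives
$$
1-\pi v\cot\pi v=\sum_{k\ge1}\frac{2v^2}{k^2-v^2}\le\frac{\pi^2}3\,\frac{v^2}{1-v^2}.
$$
Since $\int_0^1\log\frac{v^2}{1-v^2}\,dv=-\log4$, we conclude that $\mathcal J'(1)\le\log(e\pi/12)$. This number is negative because $e\pi<9$.
\end{proof}

\end{document}
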